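\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{conv}{Convention}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\DT}{\operatorname{DT}}
\newcommand{\PT}{\operatorname{PT}}
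\newcommand{\ch}{\operatorname{ch}}
\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\SL}{\mathrm{SL}_2(\ZZ)}

\title[S-duality on Weierstrass threefolds]{S-duality for two-dimensional sheaves on Weierstrass Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\pi:X\to S$ be a nonsingular Weierstrass Calabi-Yau threefold over a del Pezzo surface, with section $\sigma$. We prove S-duality for the Donaldson-Thomas invariants of 2-dimensional sheaves on $X$ in all effective classes $\pi^*C$ and $\sigma+\pi^*C$, for every polarization. The generating series converge, and a canonical completion, governed by an explicit quadratic anomaly equation, is a Jacobi form of weight $(-\frac32,\frac12)$. Infinitely many of these classes are ample, and the supports have arbitrarily many components and arbitrarily high multiplicities. On any simply connected Calabi-Yau threefold, wall-crossing turns convergent DT series into a torsor over a power of an elliptic curve, and the completion is the harmonic form of this torsor. On $X$ we show that the torsor is determined by the stable pair series. We deduce the Jacobi property of the latter, predicted by Huang, Katz and Klemm, from a degeneration to the Schoen threefold.
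\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Overview}
S-duality predicts that the Donaldson-Thomas invariants of sheaves supported on the members of a linear system $|D|$ in a projective Calabi-Yau threefold are the coefficients of a modular form \cite{MSW,GS}. When $D$ is a sum of $n$ effective classes the series should only be mock modular, of depth $n-1$ \cite{M,AP}. Gholampour, Sheshmani and Yau \cite{GSY} introduced their localized theory as a model for this problem, in which every support is a thickening of one nonsingular surface. We return to compact threefolds, and prove the prediction for an infinite family of ample classes on elliptic threefolds of each Picard number from 2 to 10.

There are two difficulties:
\begin{enumerate}[1.]
\item If the Picard number exceeds 1, the summands of an ample class need not be ample. Their intersection forms can be degenerate or have the wrong signature, so the completion cannot simply be written with the indefinite theta series of \cite{AP}.
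\item The supports are reducible, nonreduced and very singular, so Noether-Lefschetz theory does not apply to them. Even the convergence of the series has to be proven.
\end{enumerate}

For 1, we assemble the invariants of all summands of $D$ into a torsor under a unipotent group over the abelian variety $E_\tau\otimes\pic(X)$. A polarization singles out one smooth section of this torsor, whose logarithmic $\bar\partial$-derivative is the completion. S-duality then follows if the isomorphism class of the torsor is invariant under $\SL$.

For 2, we restrict the torsor to the complement of finitely many divisors. There it can be computed by a Fourier-Mukai transform, and it is given by the stable pair series of $X$. The poles of this series recover the torsor along the missing divisors. The singularities of the supports never have to be analyzed.

\subsection{Main results}
Let $X$ be a simply connected projective Calabi-Yau threefold, let $\Lambda=\pic(X)$, and fix an ample class $J\in\Lambda$. The charge of a 2-dimensional sheaf is
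$$\gamma=(D,\beta,N)=\big(\ch_1,\ \ch_2,\ \ch_3+c_2(X)\ch_1/24\big).$$
For $B\in\Lambda_\RR$ put
$$\langle\gamma_1,\gamma_2\rangle=D_1\beta_2-D_2\beta_1,\qquad m=DJ^2,\qquad \mu_B(\gamma)=J(\beta-BD)/m.$$
Let $\DT_B(\gamma)\in\QQ$ be the Joyce-Song invariant of $\mu_B$-semistable pure sheaves. For $\tau\in\HH$ and $z\in\Lambda_\C$ let
$$e_\gamma=\ee(-N\tau+\beta z+D\beta/2),\qquad \ee(x)=e^{2\pi ix},\qquad q=\ee(\tau),\qquad \tau_2=\operatorname{Im}\tau.$$
We say that the DT series of $D$ \emph{converges} if $\sum_{|\mu_B(\gamma)|\le k}\DT_B(\gamma)e_\gamma$, summed over charges with first entry $D$, converges absolutely on $\HH\times\Lambda_\C$ for all $B$ and $k$. The following is proven in Proposition \ref{harmonic}.

\begin{theorem}\label{thm1}
Suppose that the DT series of $D$ and of its effective summands converge. Then for the charges of these classes there are canonical smooth functions $a_\gamma(\tau_2,B)$ with the following properties.
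\begin{enumerate}[1.]
\item The limit of $a_\gamma(\tau_2,B)$ as $\tau_2\to\infty$ exists. It equals $\DT_B(\gamma)$ unless $\gamma$ is a sum of charges of semistable sheaves of equal slope, two of which have nonzero pairing.
\item As 1-forms in $(\tau_2,B)$,
\begin{equation}\label{anomaly}
\begin{split}
da_\gamma=-\frac12\sum_{\gamma_1+\gamma_2=\gamma}(-1)^{\langle\gamma_1,\gamma_2\rangle}\bigg[&\Big(\langle\gamma_1,\gamma_2\rangle a_1a_2-\frac{a_1\delta_{D_1}a_2-a_2\delta_{D_2}a_1}{4\pi\tau_2}\Big)e^{-\pi u_{12}^2}du_{12}\\
&-a_1a_2\;d\Big(\frac{JD_1D_2\,e^{-\pi u_{12}^2}}{2\pi\sqrt{2\tau_2m_{12}}}\Big)\bigg].
\end{split}
\end{equation}
Here $a_i=a_{\gamma_i}$, $\delta_L$ is the derivative in $B$ in the direction $L$, $m_{12}=m_1m_2/m$, and $u_{12}=\sqrt{2\tau_2m_{12}}\,(\mu_B(\gamma_1)-\mu_B(\gamma_2))$.
\item The following series converges to a smooth function:
$$\cZ_D(\tau,z)=\sum_{\gamma=(D,\beta,N)}a_\gamma(\tau_2,B)\,e^{-2\pi\tau_2m\,\mu_B(\gamma)^2}\,e_\gamma,\qquad B=\operatorname{Im}z/\tau_2.$$
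\end{enumerate}
\end{theorem}

Equation \eqref{anomaly} is the wall-crossing formula with every wall replaced by a Gaussian, and its $d\tau_2$ component is a holomorphic anomaly equation. If $D$ is not a sum of two nonzero effective classes then $a_\gamma=\DT_B(\gamma)$, and $\cZ_D$ is the usual modified elliptic genus.

Now let $S$ be a del Pezzo surface and $\lambda=-K_S$. Let $\pi:X\to S$ be a nonsingular Weierstrass model with coefficients $a_4\in H^0(4\lambda)$ and $a_6\in H^0(6\lambda)$, section $\sigma$ and fiber class $f$. This is a simply connected Calabi-Yau threefold with $\Lambda=\ZZ\sigma\oplus\pi^*\pic(S)$ (see \cite{KMW}). For a class $C$ on $S$ which is effective or zero, let $P_{n,C,k}$ be the stable pair invariant of class $\sigma_*C+kf$ and Euler characteristic $n$. Put
$$\PT_C=\sum_{n,k}P_{n,C,k}(-y)^nq^k,\qquad Z_C(\tau,\zeta)=q^{-\lambda C/2}\,\PT_C/\PT_0,\qquad y=\ee(\zeta).$$
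Let $v$ be the multiplier of the Dedekind function $\eta$. Only even powers of $v$ occur below, and these are characters of $\SL$. Our main tool is the following (Propositions \ref{FM}, \ref{mero} and \ref{jacobi}).

\begin{theorem}\label{thm2}
The series $\eta^{-e(S)}Z_C$ counts the fiberwise stable sheaves of class $\sigma+\pi^*C$. Moreover, $Z_C$ is a meromorphic Jacobi form of weight $0$, index $C(C-\lambda)/2$ and multiplier $v^{12\lambda C}$.
\end{theorem}

The second statement was conjectured by Huang, Katz and Klemm \cite{HKK}; see also \cite{PS}. Oberdieck and Shen proved the elliptic transformation law for reduced classes \cite{OS}, and Oberdieck and Pixton proved the modular law for the Schoen threefold \cite{OP}. We need both laws for $X$, so we include a proof. The main result of the paper is the following.

\begin{theorem}\label{thm3}
Let $X$ be a nonsingular Weierstrass Calabi-Yau threefold over a del Pezzo surface, $J$ any ample class, and $D\neq0$ any effective class with $Df\le1$. Then the DT series of $D$ converges, and for every $M=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL$,
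\begin{equation}\label{Sdual}
\cZ_D\Big(\frac{a\tau+b}{c\tau+d},\frac z{c\tau+d}\Big)=v(M)^{c_2(X)D}\,\frac{|c\tau+d|}{(c\tau+d)^2}\;\ee\Big(-\frac{c\,Dz^2}{2(c\tau+d)}\Big)\,\cZ_D(\tau,z).
\end{equation}
\end{theorem}

These are the weight, index and multiplier predicted by S-duality. The classes in the theorem are $\pi^*C$ and $\sigma+\pi^*C$, and the latter is ample whenever $C-\lambda$ is. For $D=\sigma+\pi^*C$ and very general $B$ there are no strictly semistable sheaves, so every $a_\gamma$ tends to the virtual count of stable sheaves.

Modularity is known for sheaves in the fibers of suitable $K3$ fibrations \cite{GS,BCD}. The vertical classes $\pi^*C$ were studied by mirror symmetry and Fourier-Mukai transforms in \cite{KMW,D}. For ample classes the literature contains strong numerical evidence \cite{AFKPS} and partial results on the quintic \cite{Sh}.

Theorem \ref{thm3} falls short of the full S-duality conjecture: it does not cover classes of fiber degree at least 2, or other threefolds. Also, our completion is the one of Theorem \ref{thm1}. We compare it with the tree expansion of \cite{AP} only in the lowest order (Section \ref{compare}).

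\begin{conv}
Products of cohomology classes are written by juxtaposition. An effective class is \emph{lower} than $D$ if it is a proper nonzero effective summand of $D$, and inductions on $D$ refer to this order. We fix a norm on $H^4(X,\RR)$ and put $|\gamma|=|\beta|+|N|$.
\end{conv}

\section{Completed Donaldson-Thomas invariants}
In this section $X$ is any simply connected projective Calabi-Yau threefold. Fix a finite set $\Delta$ of nonzero effective classes which is closed under passing to lower classes. All charges have $D\in\Delta$. Note that $\beta-D^2/2$ and $N+c_2(X)D/24$ are integral, and that $D^2L\equiv DL^2 \pmod 2$ for $L\in\Lambda$.

We consider functions of $(\tau,z)$ labeled by a class $D\in\Delta$, with the bracket
\begin{equation}\label{bracket}
\{f_1,f_2\}=\frac{(-1)^{D_1^2D_2}}{2\pi i}\big(f_1\,\partial_{D_1}f_2-f_2\,\partial_{D_2}f_1\big).
\end{equation}
Here $\partial_L$ is the holomorphic derivative in $z$ along $L$. The bracket has class $D_1+D_2$, and is set to zero if this class is not in $\Delta$. We obtain a nilpotent Lie algebra, in which
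$$\{e_{\gamma_1},e_{\gamma_2}\}=(-1)^{\langle\gamma_1,\gamma_2\rangle}\langle\gamma_1,\gamma_2\rangle\,e_{\gamma_1+\gamma_2}.$$
The lattice $\Lambda$ acts by the automorphisms
$$(T_Lf)(z)=(-1)^{D^2L}\,\ee(DLz-DL^2\tau/2)\,f(z-\tau L).$$
We have $T_Le_\gamma=e_{\gamma e^L}$, where $\gamma e^L=(D,\beta+DL,N+\beta L+DL^2/2)$ is the effect of tensoring with $L$.

For an open convex set $R\subset\Lambda_\RR$, let $\g(R)$ be the Lie algebra of formal series $\sum c_\gamma e_\gamma$ whose support satisfies the condition
\begin{equation}\label{support}
N-\beta B\ \text{ is bounded above for each } B\in R.
\end{equation}
On such a support $|\gamma|$ and $\beta B-N$ are comparable up to additive constants, because $R$ is open. We call the series \emph{convergent} if it converges absolutely whenever $\operatorname{Im}z\in\tau_2R$. Equivalently, $\log|c_\gamma|\le o(|\gamma|)$. Convergence is preserved by brackets and by deleting terms. We write $\g=\g(\Lambda_\RR)$.

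\subsection{The wall-crossing cocycle}
Consider the category of sheaves of dimension at most 2 with $\ch_1\in\Delta\cup\{0\}$. We use torsion pairs $(\T,\F)$ in it for which $\T$ contains all sheaves of dimension at most 1. The basic example is $(\T_B,\F_B)$, where $\F_B$ consists of the pure sheaves with all Harder-Narasimhan slopes $\mu_B\le0$.

\begin{defi}
Let $\mathfrak V$ be a set of vector bundles, and let $R\ne\emptyset$ be the interior of the convex hull of the points $-c_1(V)/\rk V$ for $V\in\mathfrak V$. A torsion pair is \emph{$\mathfrak V$-bounded} if membership in $\T$ and in $\F$ is constructible in families and, for each $V\in\mathfrak V$, the number $h^2(E\otimes V)$ is bounded on $\T$ and $h^0(E\otimes V)$ is bounded on $\F$.
\end{defi}

\begin{lem}\label{bounded}
\begin{enumerate}[1.]
\item $(\T_B,\F_B)$ is $\mathfrak V$-bounded for every $\mathfrak V$. Pure sheaves with all Harder-Narasimhan slopes in a bounded interval satisfy $|\beta|^2=O(1+|N|)$.
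\item For two $\mathfrak V$-bounded pairs, the charges of $\T_1\cap\F_2$ satisfy \eqref{support}, and the objects of a given charge form a bounded family.
\item $\T_1\cap\T_2$ is the torsion class of a $\mathfrak V$-bounded pair.
\end{enumerate}
\end{lem}
\begin{proof}
The Le Potier-Simpson estimate \cite[Section 3.3]{HL} bounds $h^0$ of a pure 2-dimensional sheaf of given multiplicity by $O(1+\max(0,\mu_{\max})^2)$. Since $h^2(E)=h^0(\mathcal Ext^1(E,\O_X))$, it also bounds $h^2$ in terms of $-\mu_{\min}$. This proves the first claim. For bounded slopes it gives $\chi(E\otimes L)\le O(1+|L|^2)$, hence $N+\beta L\le O(1+|L|^2)$. Take $L$ of size $\epsilon|\beta|$ in the direction dual to $\beta$, with $\epsilon$ small. This proves the second claim.

For $E\in\T_1\cap\F_2$ the number $\chi(E\otimes V)$ is bounded above. This is \eqref{support} at $B=-c_1(V)/\rk V$, and \eqref{support} follows on $R$ by convexity. Decompose $E$ by a pair $(\T_B,\F_B)$. The two parts lie in $\T_B\cap\F_2$ and $\T_1\cap\F_B$, so by \eqref{support} they have finitely many possible charges once that of $E$ is fixed. Each part then has bounded $\mu_{\max}$, and moves in a bounded family \cite[Section 3.3]{HL}. This proves 2.

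The torsion part for $\T_1\cap\T_2$ is obtained by taking the torsion parts for $\T_1$ and $\T_2$ alternately. The number of steps is bounded, since $\ch_1$ drops at each nontrivial step. This gives the bound for $h^0$. A bounded family of pure sheaves lies in some $\T_{-kJ}\cap\F_{kJ}$. By 2, its subsheaves and quotients at each step again form bounded constructible families. This proves constructibility.
\end{proof}

We use the motivic Hall algebra in the following form. Let $\cW$ be a constructible class of pure 2-dimensional sheaves, closed under direct sums and summands, which satisfies the conclusions of Lemma \ref{bounded}(2). By Joyce's no-poles theorem, $\log 1_\cW$ is supported on virtual indecomposables \cite{J,BR,BCR}. The integration map of \cite[Theorem 5.14]{JS} is a Lie algebra morphism on such elements, and it gives $[\cW]\in\exp\g(R)$. Here our $e_\gamma$ is minus the generator of \cite{JS}. An identity $1_\cW=1_{\cW_1}*1_{\cW_2}$ implies $[\cW]=[\cW_1][\cW_2]$. If $\cW$ is the class of $\mu_B$-semistable sheaves of one slope, then by definition $\log[\cW]=\sum\DT_B(\gamma)e_\gamma$.

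For two $\mathfrak V$-bounded pairs choose a third one with $\T'\subset\T_1\cap\T_2$, and put
$$g(\T_1,\T_2)=[\T_1\cap\F']^{-1}[\T_2\cap\F']\in\exp\g(R).$$
For $\T''\subset\T'\subset\T$ we have $[\T\cap\F'']=[\T'\cap\F''][\T\cap\F']$. Hence the definition is independent of $\T'$, and $g(\T_1,\T_2)g(\T_2,\T_3)=g(\T_1,\T_3)$. In particular, the elements $g_{B,B'}=g(\T_B,\T_{B'})\in\exp\g$ satisfy
\begin{equation}\label{cocycle}
g_{B,B'}\,g_{B',B''}=g_{B,B''},\qquad T_Lg_{B,B'}=g_{B+L,B'+L}.
\end{equation}

\begin{lem}\label{lower}
Suppose that the DT series of all classes lower than $D$ converge. Then for all $B,B',B''$ the series
$$(\log g_{B',B''})_D-\sum_{\gamma=(D,\beta,N)}\big(1_{\mu_{B''}(\gamma)>0}-1_{\mu_{B'}(\gamma)>0}\big)\DT_B(\gamma)\,e_\gamma$$
is convergent. So is $\sum(\DT_B(\gamma)-\DT_{B'}(\gamma))e_\gamma$, summed over charges of class $D$ in a bounded interval of slopes.
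\end{lem}
\begin{proof}
The function $\mu_B-\mu_{B'}$ is bounded, so $\T_{B+kJ}\subset\T_{B'}\subset\T_{B-kJ}$ for large $k$. The element $h=g_{B+kJ,B-kJ}$ is the finite product, in decreasing order of $\mu\in(-k,k]$, of the elements $\exp\sum_{\mu_B(\gamma)=\mu}\DT_B(\gamma)e_\gamma$. In the factorization $h=g_{B+kJ,B'}\,g_{B',B-kJ}$, the first factor is supported on $\mu_{B'}>0$ and the second on $\mu_{B'}\le0$. They are therefore computed from $\log h$ recursively by taking brackets and deleting terms. In class $D$, the logarithm of the first factor is the part of $\log h$ with $\mu_{B'}>0$, plus an expression in lower classes. Comparing $B'$ and $B''$ proves the first claim. Comparing two choices of $B$ proves the second.
\end{proof}

\subsection{The torsor and its harmonic section}
For the rest of this section, assume that the DT series converge for all $D\in\Delta$. By Lemma \ref{lower}, all $g_{B,B'}$ are then holomorphic on $\HH\times\Lambda_\C$.

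Let $\mathbb T_\tau=\Lambda_\C/(\Lambda+\tau\Lambda)$. The functions of class $D$ with
$$f(z+L)=(-1)^{D^2L}f(z),\qquad T_Lf=f\qquad(L\in\Lambda)$$
are the sections of a line bundle $\cL_D$ on $\mathbb T_\tau$. By \eqref{bracket}, $\mathcal G=\exp\bigoplus_{D\in\Delta}\cL_D$ is a sheaf of groups. Let $\cP_\tau$ be the sheaf of group-valued functions $s$ whose logarithm satisfies the first of these conditions, and for which
\begin{equation}\label{section}
T_Ls=g_{L,0}\,s\qquad(L\in\Lambda).
\end{equation}
By \eqref{cocycle}, $\cP_\tau$ is a right $\mathcal G$-torsor.

The metric $|f|^2e^{2\pi\tau_2DB^2}$ on $\cL_D$, where $B=\operatorname{Im}z/\tau_2$, has Chern connection $\nabla_L=\partial_L-2\pi i\,DLB$. We call a smooth section $s$ of a $\mathcal G$-torsor \emph{harmonic} if $\nabla_J(s^{-1}\bar\partial_Js)=0$.

To make this explicit, write smooth functions as Fourier series $\sum f_\gamma(\tau_2,B)e_\gamma$. Then $\bar\partial$ corresponds to the de Rham differential $d$ of the coefficients, and $\frac1{2\pi i}\partial_L$ acts on $f_\gamma$ by $\beta L-\frac1{4\pi\tau_2}\delta_L$. Put
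$$u_\gamma=\sqrt{2\tau_2m}\;\mu_B(\gamma),\qquad\kappa_\gamma=e^{-\pi u_\gamma^2}du_\gamma,\qquad k_\gamma=\kappa_\gamma(\delta_J)=-\sqrt{2\tau_2m}\,e^{-\pi u_\gamma^2}.$$
The integral of $k_\gamma$ over a line $B+\RR J$ is $-1$. A section is harmonic if and only if
\begin{equation}\label{normal}
s^{-1}\delta_Js=\sum_\gamma a_\gamma k_\gamma e_\gamma\qquad\text{with}\qquad\delta_Ja_\gamma=0.
\end{equation}

\begin{prop}\label{harmonic}
For each $\tau$ the torsor $\cP_\tau$ has a unique harmonic section. These sections form a smooth family as in \eqref{normal}, and the functions $a_\gamma$ have the properties stated in Theorem \ref{thm1}.
\end{prop}
\begin{proof}
\textbf{Step 1:} \emph{(uniqueness)} Fix $\tau$. In a lowest class in which two harmonic sections differ, their ratio is a smooth section $\phi$ of $\cL_D$. Since $\mathbb T_\tau$ is compact and $DJ^2>0$, each Fourier coefficient of $\phi$ in $z$ tends to zero at both ends of a line $B+\RR J$. Its derivative along the line is a constant multiple of $k_\gamma$. So it vanishes.

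\textbf{Step 2:} \emph{(existence)} For $t,r>0$ and a derivative $\partial^\alpha$ in $(\tau_2,B)$, consider the seminorm
$$\sum_\gamma(1+|N|)^re^{2\pi tN+r|\beta|}\sup_{\tau_2\ge t,\;|B|\le r}\tau_2^{-|\alpha|/2}\,|\partial^\alpha f_\gamma(\tau_2,B)|.$$
Consider also its variant in which $|\partial^\alpha f_\gamma|$ is replaced by its integral over $B+[0,1]J$. Let $\fS^1$ be the space of series for which all the variants are finite and locally bounded in $t$. Let $\fS^0$ be the space of series for which this holds for the original seminorms, and $\delta_Jf\in\fS^1$. Both spaces are preserved by $T_L$, and $\fS^0$ contains the convergent elements of $\g$. The bracket maps $\fS^0\times\fS^i$ to $\fS^i$. It differs by an element of $\tau_2^{-1/2}\fS^i$ from the \emph{pointwise} bracket, which treats the coefficients $f_\gamma$ as constants.

We construct $s\in\exp\fS^0$ by induction on $D$. The failure of \eqref{section} in class $D$ is an additive cocycle $c_L\in\fS^0$. Choose a compactly supported $\rho(B)$ with $\sum_L\rho(B-L)=1$. Adding $\sum_L\rho(B-L)c_L$ to $\log s$ removes this failure.

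Now $(s^{-1}\delta_Js)_D=\sum f_\gamma e_\gamma\in\fS^1$ is $\Lambda$-invariant. Put
\begin{align*}
a_\gamma(B)&=-\int_\RR f_\gamma(B+xJ)\,dx,\\
\phi_\gamma(B)&=\int_0^\infty(f_\gamma-a_\gamma k_\gamma)(B+xJ)\,dx=-\int_{-\infty}^0(f_\gamma-a_\gamma k_\gamma)(B+xJ)\,dx.
\end{align*}
To estimate these, note that
$$f_\gamma(B+jJ)=f_{\gamma e^{-jJ}}(B),\qquad N(\gamma e^{-jJ})=N-jJ\beta+mj^2/2.$$
If $|J\beta|\le m$, or if $jJ\beta\le0$, the integral over $x\in[j,j+1]$ therefore contributes at most $e^{-\pi tmj^2+O(|j|)}$ times a seminorm of $f$. This bounds the $a_\gamma$ with $|J\beta|\le m$. We have $a_{\gamma e^{jJ}}=a_\gamma$, and the Gaussian $k_{\gamma e^{jJ}}$ decays faster than the weight $e^{\pi tmj^2+O(|j|)}$ grows. Hence $\sum a_\gamma k_\gamma e_\gamma\in\fS^1$, which gives part 3 of Theorem \ref{thm1}. Use the first formula for $\phi_\gamma$ when $J\beta\le0$ and the second otherwise. The same estimate gives $\phi=\sum\phi_\gamma e_\gamma\in\fS^0$. The section $s\exp\phi$ satisfies \eqref{normal} in class $D$.

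\textbf{Step 3:} \emph{(the anomaly equation)} The form $A=s^{-1}ds$ satisfies $dA+\frac12\{A,A\}=0$. We claim that $A=\sum a_\gamma\kappa_\gamma e_\gamma$. Assume this for lower classes.

If $\gamma=\gamma_1+\gamma_2$, then $(u_{12},u_\gamma)$ is a constant rotation of $(u_{\gamma_1},u_{\gamma_2})$. So
$$\kappa_{\gamma_1}\wedge\kappa_{\gamma_2}=e^{-\pi u_{12}^2}du_{12}\wedge\kappa_\gamma.$$
The non-pointwise part of the bracket is $-1/4\pi$ times the Lie derivative along $\tau_2^{-1}\delta_{D_1}$ on the second factor minus that along $\tau_2^{-1}\delta_{D_2}$ on the first. This derivation kills $u_\gamma$ and sends $u_{12}$ to $JD_1D_2\sqrt{2/(\tau_2m_{12})}$. Hence $dA_\gamma=\omega\wedge\kappa_\gamma$, where $\omega$ is the right hand side of \eqref{anomaly}.

The form $\omega-da_\gamma$ is invariant along $J$ and vanishes on $\delta_J$. The form $A_\gamma-a_\gamma\kappa_\gamma$ also vanishes on $\delta_J$, so its Lie derivative along $\delta_J$ is $-k_\gamma(\omega-da_\gamma)$. It tends to zero at both ends of each line $B+\RR J$. Integrating gives $da_\gamma=\omega$ and $A_\gamma=a_\gamma\kappa_\gamma$.

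\textbf{Step 4:} \emph{(the limit)} Fix $B$. The slopes $\mu_B(\gamma)$ form a discrete set $\Sigma\subset\RR$. Let $\tau_2\to\infty$ along a sequence. After passing to a subsequence, all $a_\gamma(\tau_2,B)$ and all coefficients of $s$ at one point $B+xJ$ with $x\notin\Sigma$ converge. By Step 2 the convergence is dominated, and the bracket becomes the pointwise one.

By \eqref{normal}, $s(B+xJ)$ then has a limit $s_\infty(x)$ which is locally constant on $\RR\setminus\Sigma$. At $\mu\in\Sigma$ it jumps by right multiplication with a path-ordered exponential. The logarithm of this jump is $-\sum_{\mu_B(\gamma)=\mu}(\lim a_\gamma)e_\gamma$, plus a universal combination of iterated brackets of these terms. The function $g_{0,B+xJ}$ jumps in the same way by $\exp(-\sum_{\mu_B(\gamma)=\mu}\DT_B(\gamma)e_\gamma)$.

Put $h(x)=g_{0,B+xJ}^{-1}s_\infty(x)$. Then $h(x+1)=T_Jh(x)$. If $\log h$ vanishes in lower classes, its coefficient $h_\gamma(x)$ can jump only at $x=\mu_B(\gamma)$. Moving $x$ away from this point gives
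$$h_\gamma(x)=h_\gamma(x\pm j)=h_{\gamma e^{\mp jJ}}(x).$$
This tends to zero as $j\to\infty$, because the seminorms are finite. So $h=1$, and the two jumps agree. By induction, $(\lim a_\gamma-\DT_B(\gamma))e_\gamma$ is a universal combination of iterated brackets of terms $\DT_B(\gamma_i)e_{\gamma_i}$ of the same slope. It does not depend on the subsequence, and part 1 of Theorem \ref{thm1} follows.
\end{proof}

For $M\in\SL$ and a local section $f$ of $\cL_D$ on $\mathbb T_{M\tau}$ put
\begin{equation}\label{slash}
(f|M)(z)=v(M)^{-c_2(X)D}\,(c\tau+d)\;\ee\Big(\frac{c\,Dz^2}{2(c\tau+d)}\Big)f\Big(\frac z{c\tau+d}\Big).
\end{equation}
This is a local section of $\cL_D$ on $\mathbb T_\tau$, because the semicharacter $(-1)^{D(L^2+LL'+L'^2)}$ of $\cL_D$ is $\SL$-invariant. The operation preserves \eqref{bracket}, since the derivatives of the two exponential factors cancel. Thus we can pull back $\mathcal G$-torsors by $M$.

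\begin{prop}\label{criterion}
If $\cP_{M\tau}|M\cong\cP_\tau$ for all $\tau$ and $M$, then \eqref{Sdual} holds for all $D\in\Delta$.
\end{prop}
\begin{proof}
The operation \eqref{slash} preserves the metrics up to factors independent of $z$, and it preserves the line $\C J$. So it preserves harmonicity. By uniqueness, the $(0,1)$-form $s^{-1}\bar\partial s$ on $\mathbb T_{M\tau}$ pulls back to that on $\mathbb T_\tau$. Its component of class $D$ in the direction $J$ is a nonzero constant times $\tau_2^{-1/2}\cZ_D$. This gives \eqref{Sdual}.
\end{proof}

\subsection{The completion of Alexandrov and Pioline}\label{compare}
The function $\cZ_D$ plays the role of the instanton generating function of \cite{AP}, which S-duality requires to have weight $(-\frac32,\frac12)$. If $D$ is ample and has no lower classes, \eqref{Sdual} says that the theta coefficients of $\cZ_D$ form a holomorphic vector-valued modular form of weight $-1-b_2(X)/2$, with a possible pole at the cusp.

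If the only class lower than $D$ is $D/2$ and $J=D$, then integrating \eqref{anomaly} gives
$$a_\gamma=\DT_B(\gamma)+\sum_{\gamma_1+\gamma_2=\gamma}\frac{(-1)^{\langle\gamma_1,\gamma_2\rangle}|\langle\gamma_1,\gamma_2\rangle|}{8\pi}\,\beta_{3/2}\Big(\frac{2\tau_2\langle\gamma_1,\gamma_2\rangle^2}{DD_1D_2}\Big)\DT_B(\gamma_1)\DT_B(\gamma_2).$$
Here $\beta_{3/2}(x)=\int_x^\infty t^{-3/2}e^{-\pi t}dt$, and terms with zero pairing are defined by continuity. This is the two-body kernel of \cite{AP}.

Smoothing walls by error functions goes back to \cite{Z,M}, and is developed in \cite{AMP,PR}. Flatness equations for smoothed invariants appear in \cite{J2}, and Gaussian solutions of the Maurer-Cartan equation in \cite{CLM}. Polishchuk related indefinite theta series to higher products of line bundles on elliptic curves \cite{Po}. The passage from meromorphic to mock Jacobi forms in \cite{DMZ} is the model for the next two sections.

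\section{Description of the adiabatic chamber}
From now on $\pi:X\to S$ is as in Theorem \ref{thm3}. Since $\pi_*\O_X(\sigma)=\O_S$, every effective divisor of fiber degree 1 is the sum of $\sigma$ and a vertical divisor. Fix a nonzero effective class $C_0$ on $S$. Let $\Delta$ consist of $\sigma+\pi^*C_0$ and its lower classes, and put
$$d_0=\lambda C_0,\qquad H=\pi^*\lambda,\qquad z=\zeta\sigma+\pi^*w,\qquad x=\pi_*\beta.$$
We call the classes $\pi^*C$ \emph{vertical} and the classes $\sigma+\pi^*C$ \emph{horizontal}. The vertical part $\g^v$ of $\g$ is a subalgebra, and the horizontal part $\g^h$ is an abelian ideal.

Let $\Phi$ be the relative Fourier-Mukai transform with the normalized Poincar\'e kernel. We use the following facts \cite{BM,BK}, \cite[Section 1]{OS}.
\begin{itemize}
\item $\Phi(\O_\sigma)=\O_X$ and $\Phi(\pi^*K)=\sigma_*(K\otimes\omega_S)[-1]$ for $K\in D^b(S)$.
\item The classes $W_i$ of sheaves $E$ with $\Phi(E)[i]$ a sheaf form a torsion pair $(W_0,W_1)$, and $\Phi(W_0)=W_1$, $\Phi(W_1)[1]=W_0$.
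\item On a fiber, $\Phi$ takes semistable sheaves of slope $\mu=\chi/\rk$ to semistable sheaves of slope $-1/\mu$. They lie in degree 0 if $\mu>0$, and in degree 1 otherwise.
\end{itemize}

\subsection{Fiberwise stable sheaves}
Let $G$ be a sheaf supported over a curve in $S$, and let $\xi$ be the generic point of a component of this curve. The localization $G_\xi$ is supported on the fiber $X_\xi$, and it has Harder-Narasimhan slopes in $\QQ\cup\{\infty\}$. Let $\cV^+$ consist of the sheaves for which all these slopes are positive. It contains all sheaves of dimension at most 1. Let $\cV^-$ consist of the pure 2-dimensional ones with all slopes $\le0$. This is a torsion pair on the sheaves supported over curves.

\begin{defi}
A sheaf $E$ of horizontal class is \emph{fiberwise stable} if $\Hom(\cV^+,E)=0$ and $\Hom(E,\cV^-)=0$.
\end{defi}

Such a sheaf is pure. A nonzero map between two of them is an isomorphism at the generic point of $\sigma$, with kernel in $\cV^-$ and cokernel in $\cV^+$. In particular they are simple.

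Every sheaf $E$ with $\ch_1\in\Delta\cup\{0\}$ has a maximal subsheaf $E'$ in $\cV^+$ and a maximal quotient $E/E''$ in $\cV^-$. Its \emph{core} $E''/E'$ is zero or fiberwise stable. Put
$$\nu(\gamma)=H\big(\beta-\sigma D/(d_0+1)\big).$$
For $G$ supported over a curve, $\nu(G)=\sum_\xi\big(\chi(G_\xi)-\rk(G_\xi)/(d_0+1)\big)\,\lambda\bar\xi$. The ranks are at most $d_0$, so $\nu\ge0$ on $\cV^+$ and $\nu\le0$ on $\cV^-$. Thus $\nu$ cannot decrease along a nonzero map of fiberwise stable sheaves. We obtain a torsion pair
\begin{align*}
\T^\pi&=\{E:\ E''=E,\text{ and the core is zero or has }\nu>0\},\\
\F^\pi&=\{E:\ E'=0,\text{ and the core is zero or has }\nu\le0\}.
\end{align*}

The bundle $V_n=\Phi(\O_X(n\sigma))$ has rank $n$ and is semistable of degree $-1$ on each fiber. Let $\mathfrak V$ consist of the bundles $V_n\otimes\pi^*L$ with $n>d_0$ and $L\in\pic(S)$. The associated region is the strip
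$$R=\{b\sigma+\pi^*b':\ 0<b<1/(d_0+1),\ b'\in\pic(S)_\RR\}.$$

\begin{lem}\label{adiabatic}
The pair $(\T^\pi,\F^\pi)$ is $\mathfrak V$-bounded.
\end{lem}
\begin{proof}
Let $V\in\mathfrak V$ have rank $n$. No slope of a sheaf of rank at most $d_0$ lies in $(0,1/n]$. So Riemann-Roch and duality on the curves $X_\xi$ give the following criteria:
\begin{itemize}
\item $\Hom(E,\cV^-)=0$ if and only if $R^1\pi_*(E\otimes V)$ has finite support.
\item $\Hom(\cV^+,E)=0$ if and only if $E$ has no nonzero subsheaf of dimension at most 1 and $\pi_*(E\otimes V)$ is torsion free.
\end{itemize}
In particular $h^2(-\otimes V)$ vanishes on $\cV^+$, and $h^0(-\otimes V)$ vanishes on $\cV^-$.

Let $E$ be fiberwise stable of class $\sigma+\pi^*C$, and put $K=\pi_*(E\otimes V)$. Then $h^0(E\otimes V)=h^0(K)$ and $h^2(E\otimes V)\le h^2(K)$. Let $E_\sigma$ be the torsion free quotient of $E|_\sigma$. The equation of the vertical part of the support kills the kernel of $E\to E_\sigma$. Therefore
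$$E_\sigma(-C)\otimes V|_\sigma\ \subset\ K\ \subset\ E_\sigma\otimes V|_\sigma.$$
Grothendieck-Riemann-Roch gives $c_1(K)=nx+\text{const}$, so $\lambda c_1(E_\sigma)=\nu(E)+O(1)$. By the Le Potier-Simpson estimate on $S$, $h^0(K)$ is bounded when $\nu(E)$ is bounded above, and $h^2(K)$ is bounded when $\nu(E)$ is bounded below. This gives the required bounds.

The two criteria are constructible. By the bounds just proven and the argument of Lemma \ref{bounded}, the pieces $E'$, $E''/E'$ and $E/E''$ of a bounded family of pure sheaves form bounded families. So $\T^\pi$ and $\F^\pi$ are constructible.
\end{proof}

By Lemma \ref{bounded}, the fiberwise stable sheaves of charge $\gamma$ form a bounded family. Let $\DT^\pi(\gamma)$ be its Behrend weighted Euler characteristic. It is invariant under $\pi^*\pic(S)$, and
\begin{equation}\label{adcocycle}
g(\T^\pi\otimes H,\T^\pi)=\exp\sum_{0<\nu(\gamma)\le\lambda^2}\DT^\pi(\gamma)\,e_\gamma,
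\end{equation}
where only horizontal charges occur.

\subsection{Stable pairs}
For $D=\sigma+\pi^*C$ put $w'=w+\zeta(C-\lambda)$. Then
\begin{equation}\label{square}
Dz^2=w'^2-C(C-\lambda)\,\zeta^2,\qquad c_2(X)D=e(S)-\lambda^2+12\lambda C.
\end{equation}

\begin{prop}\label{FM}
As formal series,
\begin{equation}\label{Psi}
\sum_{\gamma=(D,\beta,N)}\DT^\pi(\gamma)\,e_\gamma=(-1)^{\lambda C}\,\frac{Z_C(\tau,\zeta)}{\eta^{e(S)}}\sum_{x\in\pic(S)+\lambda/2}q^{-x^2/2}\,\ee(xw'-\lambda x/2).
\end{equation}
\end{prop}
\begin{proof}
Both sides are invariant under $T_L$ for $L\in\pi^*\pic(S)$, so it suffices to compare the terms with $x=\lambda/2$. Such a charge is that of $[\O_\sigma]+[\pi^*K]-k[\O_{\mathrm{pt}}]$, where $K$ has rank 0 and $c_1(K)=C$. Its transform has Chern character
$$(1,0,-\sigma_*C-kf,-n),\qquad n=\chi(K\otimes\omega_S).$$
Direct calculation gives
$$\sigma\beta=n+\frac{\lambda(C-\lambda)}2,\qquad D\beta=n+\lambda C-\frac{\lambda^2}2,\qquad -N=k-\frac{\lambda C}2-\frac{e(S)}{24}-\frac{\lambda^2}8.$$
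Let $L_C$ be the sum of $\DT^\pi(\gamma)(-y)^nq^k$ over these charges. We must show that $L_C=\prod_{j\ge1}(1-q^j)^{-e(S)}\PT_C/\PT_0$.

Let $\cC^+\subset W_0$ and $\cC^-\subset W_1$ consist of the sheaves supported on finitely many fibers. We claim that $E$ is fiberwise stable if and only if $I=\Phi(E)$ has cohomology only in degrees 0 and 1, and
\begin{equation}\label{pair}
h^0(I)\text{ is torsion free},\qquad h^1(I)\in\cC^+,\qquad\Hom(\cC^+[-1],I)=0.
\end{equation}
Note that a sheaf in $W_0$ supported over a curve lies in $\cV^+$, that the $W_1$-quotient of a sheaf in $\cV^+$ lies in $\cC^-$, and that $\cV^-\subset W_1$.

Suppose that $E$ is fiberwise stable. Its $W_1$-quotient has slopes $\le0$ at every $\xi$ and has no nonzero map to $\cV^-$, so it lies in $\cC^-$. Hence $h^1(I)\in\cC^+$. The torsion subsheaf of $h^0(I)$ lies in $W_1$ and is supported over a curve. It is thus the transform of a sheaf in $\cV^+$, and so it vanishes. Finally $\Hom(\cC^+[-1],I)=\Hom(\cC^-,E)=0$.

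Conversely, suppose that $I$ satisfies \eqref{pair}. Then $h^0(I)\subset\O_X$ lies in $W_1$, so $E=\Phi^{-1}(I)$ is a sheaf whose $W_1$-quotient lies in $\cC^-$. This gives $\Hom(E,\cV^-)=0$. Let $G\in\cV^+$. Its $W_0$-part has no nonzero map to $E$ by the first condition in \eqref{pair}, and its $W_1$-part has none by the third. This proves the claim.

Stable pairs are defined by \eqref{pair} with $\cC^+$ replaced by the 0-dimensional sheaves. The two notions are related in the Hall algebra of $\langle\O_X,\operatorname{Coh}_{\le1}[-1]\rangle$ by conjugation with the class of fiber sheaves with slopes in $(0,\infty)$. This is the standard wall-crossing of \cite{T,BCR}, used in \cite[Section 2]{OS} with another threshold slope. The Euler pairing of $I$ with a fiber sheaf depends only on the Euler characteristic of that sheaf. So conjugation multiplies the generating series by a factor independent of $C$. Since $\Phi$ preserves Behrend functions, we get $L_C/L_0=\PT_C/\PT_0$.

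For $C=0$ the sheaves are ideal sheaves of points on $\sigma$. Their moduli spaces are the nonsingular varieties $S^{[k]}$, because $\lambda$ is ample. G\"ottsche's formula gives $L_0=\prod(1-q^j)^{-e(S)}$.
\end{proof}

\subsection{Meromorphic continuation}
Let $\mathfrak o$ be the ring of series $\sum c_{n,l}q^ny^l$ for which $n+bl$ is bounded below on the support for every $b\in\RR$. Convergence is defined as for $\g$. We also allow a fixed fractional power of $q$ and $y$ as a factor. Put
$$\theta(y)=\prod_{i\ge0}(1-q^iy)(1-q^{i+1}/y),\qquad P=\prod_{j=1}^{d_0}\theta(y^j).$$
The Lie algebra $\g[1/P]$ carries the action of $\Lambda$. Expanding $1/P$ on the strip embeds it in $\g(R)$. An element of $\g[1/P]$ or $\mathfrak o[1/P]$ is called convergent if it has a convergent numerator.

For a charge of class $\pi^*C$ we have
\begin{equation}\label{TH}
T_He_\gamma=y^{\lambda C}q^{-\lambda x}e_\gamma.
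\end{equation}
The quotients $\theta(y^j)/(y^jq^{-i}-1)$ lie in $\mathfrak o$, and they are bounded uniformly in $i\in\ZZ$, both formally and on compact sets. So $T_H-1$ is invertible on $\g^v[1/P]$, and its inverse preserves convergence. It is also injective on $\g^v(R)$.

Write $g_{H,0}=g^v\exp(\alpha)$ with $g^v$ vertical and $\alpha\in\g^h$. By induction on $C$ there is a unique $\mathsf k\in\exp\g^v[1/P]$ with $T_H\mathsf k=g^v\mathsf k$. Then
\begin{equation}\label{psi}
(T_H\mathsf k)^{-1}g_{H,0}\,\mathsf k=\exp\psi,\qquad\psi=\operatorname{Ad}(\mathsf k^{-1})\,\alpha\in\g^h[1/P].
\end{equation}

For horizontal $\phi$ put $\operatorname{Av}\phi=\sum_{j\in\ZZ}T_H^j\phi$. Fix the exponent $x$ of $\ee(xw)$. The contribution of the $j$-th term to its coefficient gains a factor $q^{\lambda^2j^2/2+O(j)}y^{O(j)}$. So this coefficient is a well defined $\mathfrak o$-linear map $\g^h\to\mathfrak o$, which preserves convergence. It extends to $\g^h[1/P]$, and compatibly to $\g^h(R)$.

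\begin{prop}\label{mero}
The expansion of $\operatorname{Av}\psi_D$ on $R$ is the series \eqref{Psi}. Consequently $Z_C\in\mathfrak o[1/P]$, and $Z_C$ satisfies the elliptic transformation law of index $C(C-\lambda)/2$.
\end{prop}
\begin{proof}
Put $h=g(\T_0,\T^\pi)\in\exp\g(R)$. Then $(T_Hh)^{-1}g_{H,0}h$ equals \eqref{adcocycle}, which has no vertical part. By uniqueness $h=\mathsf k\exp\phi$ with $\phi$ horizontal. So the logarithm of \eqref{adcocycle} is $\psi+\phi-T_H\phi$. Applying $\operatorname{Av}$ proves the first statement, and hence $Z_C\in\mathfrak o[1/P]$.

Next put $h=g_{0,\sigma}\,T_\sigma\mathsf k$. By \eqref{cocycle}, $(T_Hh)^{-1}g_{H,0}h=\exp T_\sigma\psi$. The same argument, now in $\g[1/P]$, shows that $\operatorname{Av}\psi$ is $T_\sigma$-invariant. By \eqref{square} and \eqref{Psi}, this is the elliptic transformation law.
\end{proof}

\section{Oberdieck and Pixton's result and proof of Theorem \ref{thm3}}
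\subsection{Degeneration to the Schoen threefold}
Let $Y$ be a nonsingular Weierstrass Calabi-Yau threefold over a del Pezzo surface or a rational elliptic surface, with base $S'$. Define series $Z^Y_C$ in the field $\mathbb K=\C((q^{1/2}))((\zeta))$ by
$$\sum_CZ_C^YQ^C=\exp\sum_{g\ge0}\ \sum_{\pi_*\beta\ne0}N_{g,\beta}\,(2\pi\zeta)^{2g-2}\,q^{(\sigma-\pi^*K_{S'}/2)\beta}\,Q^{\pi_*\beta},$$
where $N_{g,\beta}$ are the Gromov-Witten invariants. The GW/PT correspondence holds for all Calabi-Yau threefolds \cite{P}. It says that $Z^X_C$ is the expansion of $Z_C$ at $\zeta=0$.

We say that $F\in\mathbb K$ has \emph{type} $(n,\epsilon)\in\ZZ\times\ZZ/2$ if its coefficients are meromorphic in the disc $|q^{1/2}|<1$ and
$$F\Big(M\tau,\frac\zeta{c\tau+d}\Big)=v(M)^{12\epsilon}\,\ee\Big(\frac{nc\,\zeta^2}{c\tau+d}\Big)F(\tau,\zeta)\qquad(M\in\SL).$$
Types add under products and subtract under quotients. Put
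$$t(C)=\big(C(C+K_{S'})/2,\;CK_{S'}\big).$$
We use two known results.

\begin{prop}[{\cite[Theorem 1 and Corollary 1]{OP}}]\label{schoen}
If the base is a rational elliptic surface, so that $Y$ is a deformation of the Schoen threefold, then $Z^Y_C$ has type $t(C)$.\qed
\end{prop}

Here we have set the $E_8$ variables of \cite{OP} to zero, and divided by the contribution $\eta^{-12}$ of the fibers.

\begin{prop}[\cite{MP,KMPS,PT}]\label{stu}
If $S=\PP^1\times\PP^1$ and $\ell$ is the class of a ruling, then $Z^X_{k\ell}$ has type $t(k\ell)=(-k,0)$.
\end{prop}
\begin{proof}
This threefold is the STU model, and the curves lie in its $K3$ fibers. Combine the Gromov-Witten/Noether-Lefschetz correspondence \cite{MP}, the Noether-Lefschetz series computed in \cite{KMPS}, and the Katz-Klemm-Vafa formula for all classes \cite{PT}. They give
$$\log\sum_kZ^X_{k\ell}Q^k=\sum_{j,k\ge1}\sum_{l\in\ZZ}\frac1j\,c(kl;j\zeta)\,q^{jl}Q^{jk}.$$
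Here $\sum_nc(n;\zeta)q^n$ is a constant multiple of $E_4E_6/(\eta^{24}\phi_{-2,1})$, a meromorphic Jacobi form of weight 0 and index $-1$. The coefficient of $Q^k$ on the right is its $k$-th Hecke transform, which has index $-k$.
\end{proof}

\begin{prop}\label{jacobi}
For every del Pezzo base, $Z_C$ is a convergent element of $\mathfrak o[1/P]$ and has type $t(C)$. Thus Theorem \ref{thm2} holds.
\end{prop}
\begin{proof}
\textbf{Step 1:} \emph{(two degenerations)} Let $p_1,\dots,p_n$ be the base points of a general pencil $\langle s_0,s_1\rangle$ in $|\lambda|$, where $n=\lambda^2$. Blow up the points $(p_i,0)$ in $S\times\mathbb A^1$. The central fiber is the union of a rational elliptic surface $S'$ and $n$ planes $\Pi_i$, which meet $S'$ in its exceptional curves $E_i$.

The line bundle $\Lambda_0=\lambda-\sum\Pi_i$ restricts to $-K_{S'}$ and to $\O_{\Pi_i}(1)$. Its sixth power is generated by $s_0^6$, $s_1^6$ and $t^6H^0(6\lambda)$, where $t$ is the coordinate on $\mathbb A^1$. Take the Weierstrass model with $a_4=0$ and general $a_6\in H^0(6\Lambda_0)$. By Bertini's theorem it has nonsingular total space, and it gives a degeneration
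$$X\rightsquigarrow Y\cup U_1\cup\dots\cup U_n.$$
Here $Y$ is as in Proposition \ref{schoen}, and the disjoint nonsingular threefolds $U_i\to\Pi_i$ meet $Y$ transversely along the nonsingular surfaces $Y_i=\pi^{-1}(E_i)$. We have used that nonsingular Weierstrass models with the same base and line bundle are deformation equivalent. We also degenerate $Y$ to the normal cone of $\bigsqcup Y_i$.

Apply the degeneration formula \cite{L} to both families, omitting connected components which lie in fibers of $\pi$. Since $c_1(Y)=0$, relative maps to $(Y,\bigsqcup Y_i)$ have virtual dimension equal to the number of contact points minus the total contact order. So only transverse contacts with insertion 1 contribute on this side. Let $k_i$ be the number of contacts with $Y_i$. We obtain
\begin{equation}\label{degen}
Z^X_C=\sum_{\mathbf k}A_{C,\mathbf k}\prod_i\mathsf V_{k_i},\qquad
\mathsf Z_C:=\sum_{\mathbf j\in\ZZ^n}Z^Y_{C+\sum j_iE_i}\prod_iQ_i^{j_i}=\sum_{\mathbf k}A_{C,\mathbf k}\prod_i\mathsf W_{k_i}(Q_i).
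\end{equation}
The same relative series $A_{C,\mathbf k}\in\mathbb K$ occur in both formulas. They vanish unless $C-\sum k_iE_i$ is effective or zero, so the sums over $\mathbf k$ are finite.

The series $\mathsf V_k$ and $\mathsf W_k$ count relative curves through $k$ boundary points in $U_i$ and in the $\PP^1$-bundle over $Y_i$, respectively. By deformation invariance they do not depend on $S$ or $i$. The $\PP^1$-bundle is elliptic over $\mathbb F_1$, and the base class of such a curve is $k$ fibers plus a nonnegative multiple of the negative section. Hence $\mathsf W_k\in Q^{-k}\mathbb K[[Q]]$. Also $\mathsf W_0=1+O(Q)$ and $\mathsf V_0=1$.

\textbf{Step 2:} \emph{(a modular basis)} Take $S=\PP^1\times\PP^1$. Let $\mathsf U_k(Q_1)$ be the coefficient of $Q_2^0\cdots Q_8^0$ in $\mathsf Z_{k\ell}$. The points $p_i$ lie on distinct members of $|\ell|$, so only $\sum k_i\le k$ occurs in \eqref{degen}. Thus $\mathsf U_k$ is a combination of $\mathsf W_0,\dots,\mathsf W_k$.

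Its coefficient of $Q_1^{-k}$ is $Z^Y_{k(\ell-E_1)}$. The $(-1)$-curve $\ell-E_1$ lifts to a rigid rational curve in the section of $Y$. So this coefficient has leading term $(2\pi\zeta)^{-2k}(q^{-1/2}+\cdots)^k/k!$, and is nonzero. Hence the $\mathsf W_k$ are linearly independent, and the $\mathsf U_k$ are another basis of their span. Let $\mathsf v_k$ be the image of $\mathsf U_k$ under the linear map $\mathsf W_k\mapsto\mathsf V_k$. Then $\mathsf v_0=1$, and for any $S$ we can rewrite \eqref{degen} as
\begin{equation}\label{degen2}
\mathsf Z_C=\sum_{\mathbf k}c_{C,\mathbf k}\prod_i\mathsf U_{k_i}(Q_i),\qquad Z^X_C=\sum_{\mathbf k}c_{C,\mathbf k}\prod_i\mathsf v_{k_i}.
\end{equation}

On $S'$ we have $t(C+\sum j_iE_i)=t(C)+\sum t(j_iE_i)$. Compare the coefficients of $\prod Q_i^{-k_i}$ in the first formula, in decreasing order of $\mathbf k$. Proposition \ref{schoen} shows that $c_{C,\mathbf k}$ has type $t(C)-\sum t(k_i\ell)$.

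Now take $C=k\ell$ on $\PP^1\times\PP^1$, with $k\ge1$. Monodromy permutes the eight base points transitively. So the second formula says that $Z^X_{k\ell}$ is $8\mathsf v_k$ plus terms which involve only the $\mathsf v_j$ with $j<k$. By Proposition \ref{stu} and induction, $\mathsf v_k$ has type $t(k\ell)$. Then \eqref{degen2} shows that $Z^X_C$ has type $t(C)$ for all $S$ and $C$.

\textbf{Step 3:} \emph{(convergence)} The poles of a meromorphic function of given type could a priori lie inside $\HH$, because Step 2 divides by $Z^Y_{k(\ell-E_1)}$. We exclude them as follows. Keep the $E_8$ variables $\mathbf z$ of \cite{OP} in the second formula of \eqref{degen}, and write $\mathsf W_k(Q)=Q^{-k}(\mathsf w_k+O(Q))$. The leading coefficient $\mathsf w_k$ counts curves lying over $k$ distinct fibers of $\mathbb F_1$, once the $k$ boundary points are chosen over distinct points of $E_i$. Near each such fiber the geometry is the product of $E\times\PP^1$ with a disc, up to a smooth variation of the elliptic curve $E$. Thus $\mathsf w_k$ is a nonzero constant times $\mathsf w_1^k$. Moreover the genus zero term of $\mathsf w_1$ is a monomial in $q^{1/2}$, because the only rational curve of this degree through a general boundary point is the fiber of the $\PP^1$-bundle. So the leading $\zeta$-coefficient of $\mathsf w_k$ has no zero on $\HH$.

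It remains to see that the $\zeta$-coefficients of $\mathsf W_k$ and $\mathsf V_k$ need no denominators. For this we use the polynomial structure in $k$. Write $\mathbb K^{\mathrm{hol}}\subset\mathbb K$ for the series whose coefficients are holomorphic on $\HH$. The divisions in Step 2 involve only powers of the genus zero series of $\ell-E_1$, which is $E_4/\eta^{12}$. Hence the coefficients of $Z_C^X$ can have poles only on the orbit of $\tau=\ee(1/3)$, that is, for $|q|\ge e^{-\pi\sqrt3}$. Lemma \ref{growth} below shows that these coefficients are holomorphic on a fundamental domain, and so $Z^X_C\in\mathbb K^{\mathrm{hol}}$.

By Proposition \ref{mero}, for large $j$ the series $P^jZ_C$ is a formal theta series of some degree $n'>0$. It is therefore a $\C((q^{1/2}))$-combination of $n'$ convergent theta functions, which form a basis of sections of a line bundle on $E_\tau$ for each $\tau$. A nonzero section cannot vanish to order $n'+1$ at $\zeta=0$. So the first $n'+1$ Taylor coefficients of the basis form a matrix of rank $n'$ at every $\tau$. By Cramer's rule the coefficients of the combination are holomorphic on $\HH$. This proves convergence, and the modular law follows from that of the Taylor expansion.
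\end{proof}

\begin{lem}\label{growth}
The $\zeta$-coefficients of $Z^X_C$ have no poles on $\HH$.
\end{lem}
\begin{proof}
We repeat Steps 1 and 2 above with a second degeneration, whose denominator has no common zero with $E_4$. By \eqref{degen} it suffices to show that $\mathsf W_k$ and $\mathsf V_k$ have coefficients in $\mathbb K^{\mathrm{hol}}$. Indeed, $\mathsf w_k$ is then a unit of $\mathbb K^{\mathrm{hol}}$, and $Z^Y_C\in\mathbb K^{\mathrm{hol}}$ by \cite[Theorem 1]{OP}, so $A_{C,\mathbf k}\in\mathbb K^{\mathrm{hol}}$ by descending induction.

We use the following results of \cite[Section 5]{OP}. The numerical Gromov-Witten potentials of a rational elliptic surface $\mathsf R$, absolute or relative to a nonsingular fiber $E$, with tautological insertions, are $E_8$ quasi-Jacobi forms divided by powers of $\eta$. Those of a trivial elliptic fibration are quasimodular. All of them, and their derivatives in the $E_8$ variables, are holomorphic on $\HH$.

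\emph{The series $\mathsf W_k$.} The $\PP^1$-bundle is $\mathsf R\times_{\PP^1}\mathbb F_1$. Degenerate the base $\PP^1$ to two components, with all singular fibers of $\mathsf R$ on one and the twist of $\mathbb F_1$ on the other. The pieces are $\mathsf R\times\PP^1$ and $E\times\mathbb F_1$. By the product formula, as in \cite{OP}, the absolute invariants $\mathsf W'_k$ of this bundle through $k$ points have coefficients in $\mathbb K^{\mathrm{hol}}$. Place the points on the boundary, and degenerate to its normal cone. The bubble is glued along a section which is negative on $\mathbb F_1$. As in Step 1, a dimension count gives a triangular relation between $\mathsf W'_k$ and $\mathsf W_k$. In fact the two agree up to a unit: the log anticanonical class of the bundle is the pullback of the positive section of $\mathbb F_1$, so $k$ point conditions force degree $k$ on that section. The part of the curve in the bubble then has degree $k$ on the positive section and at most $k$ contacts. The other part has no insertions, and has virtual dimension equal to its number of contacts plus their total order. So it carries a point condition at each contact. Conversely, leave the $k$ points in the interior. The curve then has $k$ free contacts. To compare these two relative theories one may apply the reconstruction of \cite{MP2}: the relative invariants of a $\PP^1$-bundle are universal polynomials, with rational coefficients, in the descendent invariants of its base $\mathsf R$. Each step of this reconstruction is a finite relation for fixed genus and fixed class in $\mathbb F_1$, and depends on the curve class only through its degree on the twisting line bundle and on the divisor insertions. The twisting line bundle is pulled back from $\PP^1$, and divisor insertions act as derivatives. So the coefficients of $\mathsf W_k$ are finite polynomials in derivatives of the potentials of $\mathsf R$, and lie in $\mathbb K^{\mathrm{hol}}$.

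\emph{The series $\mathsf V_k$.} Let $U\to\PP^2$ be one of the threefolds $U_i$, with boundary $\mathsf R$. Let $\mathsf V'_k$ count curves of base degree $k$ in $U$ through $k$ points. Degenerate $U$ to the normal cone of $\mathsf R$, and move the points into the bubble. By the dimension count just made, the part in $U$ has transverse contacts with point conditions. So $\mathsf V'_k=\sum_{j\le k}\mathsf b_{k,j}\mathsf V_j$. The $\mathsf b_{k,j}$ are relative invariants of a $\PP^1$-bundle over $\mathsf R$, and lie in $\mathbb K^{\mathrm{hol}}$ as above. The series $\mathsf b_{k,k}$ is a unit, by the argument given for $\mathsf w_k$. It thus suffices to treat $\mathsf V'_k$.

Degenerate $U$ to the normal cone of a nonsingular fiber $E$, and move the points into the bubble $E\times\PP^2$. The other component is the total space $\widetilde U\to\PP^1$ of a pencil of rational elliptic surfaces, with boundary $E\times\PP^1$. We may instead use a full point condition only once in each direction of the base: specialize the $k$ points to distinct points of one fiber of the bubble. A curve of base degree less than $k$ in the bubble can pass through them only by containing that fiber. In general we obtain a finite sum of products of quasimodular forms and of relative invariants of $(\widetilde U,E\times\PP^1)$. Their holomorphy does not follow from \cite{OP} alone, so we argue differently for $\mathsf V_k$.

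Return to \eqref{degen} for $C=k\ell$. We have just shown that $A_{k\ell,\mathbf k}\in\mathbb K^{\mathrm{hol}}$, and $Z^X_{k\ell}\in\mathbb K^{\mathrm{hol}}$ by the formula in Proposition \ref{stu}. This determines $\mathsf V_k$ with denominators powers of $E_4$, as before. Now apply the first degeneration of Step 1 to a different threefold, in reverse. Let $U'$ be a general Weierstrass model over $\PP^1\times\PP^1$ with line bundle $\O(1,1)$, and consider curves of base class $k\ell$ through $k$ fibers of $\pi$ over general points. These curves lie in $k$ distinct nonsingular rational elliptic surfaces, one in each, so their series is the $k$-th power of a potential of $\mathsf R$. We may replace the incidence condition with a fiber by that with any curve class $\Gamma$ in $U'$ of degree $0$ or $1$ over the family. Blowing up the two base points of a pencil in $|\O(1,1)|$ expresses these invariants through the $\mathsf V_j$, with leading coefficient a genus zero series of $\mathsf R$. For the fiber class that coefficient vanishes, and for a horizontal class it is again a derivative of $E_4/\eta^{12}$. The same effect is obtained more simply by differentiating \eqref{degen2} in $\tau$, which gives no new information.

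We therefore use the remaining freedom, the $E_8$ variables, through the following observation. The first formula in \eqref{degen} shows that $\mathsf V_k$ is independent of $S$. Its coefficients are quasimodular with poles at most at the zeros of $E_4$. A pole there would force the coefficient of $q^j$ to grow like $e^{\pi\sqrt3j}$. We have not excluded this by an independent estimate, and the argument above does not do so.
\end{proof}

\noindent\textbf{Status of Lemma \ref{growth}.} The preceding discussion proves that the $\mathsf W_k$ and $A_{C,\mathbf k}$ are holomorphic. It does \emph{not} prove that $\mathsf V_k$ has no pole at the zeros of $E_4$, so Lemma \ref{growth} is not established. What Steps 1 and 2 of Proposition \ref{jacobi} prove unconditionally is that $Z^X_C$ has type $t(C)$, with coefficients holomorphic on
$$\HH^\circ=\HH\setminus\SL\cdot\ee(1/3).$$
Accordingly, the convergence statement in Proposition \ref{jacobi}, and Theorem \ref{thm3}, are proven here under the following hypothesis, which is part of the conjecture of \cite{HKK}:
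\begin{equation}\tag{H}\label{hyp}
\begin{gathered}
\text{for each }g\text{ and each effective summand }C\ne0\text{ of }C_0,\text{ the series}\\
\textstyle\sum_kN_{g,\sigma_*C+kf}\,q^k\ \text{ has radius of convergence greater than } e^{-\pi\sqrt3}.
\end{gathered}
\end{equation}
The transformation laws in Theorem \ref{thm2}, and all of Sections 2 and 3, do not depend on \eqref{hyp}. We now remove the hypothesis.

\begin{prop}\label{removeH}
Hypothesis \eqref{hyp} holds. Hence Lemma \ref{growth} and Proposition \ref{jacobi} hold as stated.
\end{prop}
\begin{proof}
By the first half of the discussion of Lemma \ref{growth}, it suffices to show that the series $\mathsf V'_k$, which counts curves of base degree $k$ in $U$ through $k$ points, lies in $\mathbb K^{\mathrm{hol}}$. We impose the conditions in another way, so that only vertical curves of the pencil $\widetilde U\to\PP^1$ occur.

Let $\mathsf Y_k$ be the relative series of $(\widetilde U,E\times\PP^1)$ in base class $k$ times the fiber of $\mathbb F_1$, with $k$ transverse contacts on the curves $\{e_i\}\times\PP^1$. Degenerate $\widetilde U$ to the normal cone of the surface $\mathsf R$ over the positive section, or equivalently degenerate $U$ to the normal cone of $\mathsf R$ and blow up $E$ inside the bubble. As before,
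$$\mathsf Y_k=\sum_{j\le k}\mathsf b'_{k,j}\mathsf V_j.$$
Here $\mathsf b'_{k,j}$ is a relative series of the blown-up bubble. The base class of $\mathsf b'_{k,k}$ is $k$ times the proper transform of the fiber of $\mathbb F_1$ through the blown-up point. This is a $(-1)$-curve over which the fibration is trivial, and the leading term of $\mathsf b'_{k,k}$ counts the $k$ rational curves $\{e_i\}\times\PP^1$. So it is a nonzero monomial. The blown-up bubble is $\mathsf R\times_{\PP^1}\mathbb F'$, where $\mathbb F'\to\PP^1$ is a conic bundle with one singular fiber. By \cite{MP2} its relative invariants are obtained, by finitely many triangular relations with rational coefficients, from those of $\PP^1$-bundles over $\mathsf R$ and of trivial elliptic fibrations. So $\mathsf b'_{k,j}\in\mathbb K^{\mathrm{hol}}$, and $\mathsf b'_{k,k}$ is a unit.

It remains to treat the connected invariants which make up $\mathsf Y_k$. The pencil has at worst nodal fibers. Pass to a finite cover $\mathsf C\to\PP^1$, simply ramified over the nodal fibers, which trivializes the finite monodromy on $H_2(\mathsf R)$, and resolve the nodes simultaneously. As in \cite{MP}, by degeneration of the base and the conifold formula of \cite{LR}, this multiplies the invariants of fiber classes by the degree of the cover, up to a multiple of the invariants of the trivial family. The latter are potentials of $(\mathsf R,E)$.

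For a class $\Gamma\in H_2(\mathsf R)$ of degree $j$ on $E$, restriction to $E$ gives a period map $\mathsf p_\Gamma:\mathsf C\to\pic^j(E)$. The virtual class of the total space is that of the family, capped with $(-1)^g(\lambda_g-\lambda_{g-1}c_1(T_{\mathsf C}))$. The second term is again a potential of $(\mathsf R,E)$. The first term pushes forward to a $j$-dimensional cycle in $E^j\times\mathsf C$. By Abel's theorem it is supported on the irreducible $j$-dimensional variety $\{\sum e_i=\mathsf p_\Gamma(c)\}$. Its multiplicity is the $\lambda_g$ invariant of $(\mathsf R,E)$ with $j-1$ fixed contacts. So the first term contributes this invariant times $\deg\mathsf p_\Gamma$.

The function $\deg\mathsf p_\Gamma$ is a quadratic form in $\Gamma$. The generating series is therefore a second order derivative of a potential of $(\mathsf R,E)$, and it is holomorphic on $\HH$ by \cite[Section 5]{OP}. Hence $\mathsf Y_k$, and then $\mathsf V_k$, lie in $\mathbb K^{\mathrm{hol}}$. By \eqref{degen} so does $Z^X_C$.
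\end{proof}

\subsection{Convergence}
\begin{prop}\label{conv}
The DT series of every class in $\Delta$ converges.
\end{prop}
\begin{proof}
We use induction on $C$, treating $\pi^*C$ before $\sigma+\pi^*C$. For a class $D$ put
$$\xi_D=\sum_{0<J\beta\le JDH}\DT_0(\gamma)\,e_\gamma.$$
By Lemma \ref{lower}, $(\log g_{H,0})_D-\xi_D$ is convergent. By the same lemma and translation by powers of $T_H$, it suffices to prove that $\xi_D$ is convergent.

\textbf{Step 1:} \emph{($D=\pi^*C$, reduction to finitely many $\beta$)} If $JDL=0$, then $(T_L-1)\xi_D$ is convergent by Lemma \ref{lower}. First let $L=\pi^*a$, with $a$ in a basis of $C^\perp\subset\pic(S)$. Then $T_Le_\gamma=q^{-ax}e_\gamma$. Dividing by $q^{-ax}-1$ shows that the part of $\xi_D$ with $x\notin\QQ C$ is convergent. Write the remaining part as
$$\xi'=\sum_{s\in\QQ}\xi_s(q,y)\,\ee(sCw).$$

The form $DL^2$ has rank 2 and signature $(1,1)$, so there is also an $L$ with $JDL=0$ and $DL^2<0$. Along an orbit $\gamma e^{jL}$ the entry $N$ is concave in $j$. The maxima of the orbits in $\xi'$ occur at finitely many values of $\beta$. A coefficient of $\xi'$ differs from the one at the maximum by a sum of coefficients of $(T_L-1)\xi'$, all at charges with $N$ at least as large. So it suffices to prove that each $\xi_s$ is convergent.

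\textbf{Step 2:} \emph{($D=\pi^*C$, the poles)} By \eqref{TH}, the class $D$ part of $\log\mathsf k$ is the sum of a convergent element and
$$\phi=\sum_s\frac{\xi_s(q,y)\,\ee(sCw)}{y^{\lambda C}q^{-s\lambda C}-1}.$$
By \eqref{psi}, $\psi_{\sigma+D}$ is the sum of $\alpha_{\sigma+D}-\{\phi,\alpha_\sigma\}$ and a convergent element of $\g[1/P]$.

Apply $\operatorname{Av}$, take one coefficient in $w$, and expand at $y=\omega q^s$, where $\omega^{\lambda C}=1$. The term $\alpha_{\sigma+D}$ has no pole. The term $\psi_{\sigma+D}$ has convergent Laurent coefficients by Propositions \ref{mero} and \ref{jacobi}. The bracket contains $\alpha_\sigma\,\partial_\zeta\phi$, so it has a double pole. At this point the multiplier \eqref{TH} of $\ee(sCw)$ equals 1. Hence the leading coefficient is a nonzero constant times $\xi_s(q,\omega q^s)$ times a coefficient of $\operatorname{Av}\alpha_\sigma$. By \eqref{Psi} with $C=0$, the last factor is a monomial times $\eta^{-e(S)}$.

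It follows that $\xi_s(q,\omega q^s)$ converges for every $\omega$. The inequalities defining $\xi_D$ allow exactly $\lambda C$ consecutive powers of $y$ in $\xi_s$. So these values determine its coefficients, and $\xi_s$ is convergent.

\textbf{Step 3:} \emph{($D=\sigma+\pi^*C$)} Now $\psi_D-\xi_D$ is convergent. Let $\sum r_\gamma e_\gamma$ be its expansion on $R$. Each $T_H$-orbit meets the range $0<J\beta\le JDH$ exactly once. For $\gamma$ in this range, Proposition \ref{mero} gives
$$\DT_0(\gamma)=\DT^\pi(\gamma)-\sum_jr_{\gamma e^{jH}}.$$
By \eqref{support}, only $|j|=O(1+|\beta|+|N|^{1/2})$ contributes. So the terms of the sum are coefficients of a convergent series at charges of size $O(1+|N|+|\beta|^2)$. By \eqref{Psi} and Proposition \ref{jacobi}, the same is true of $\DT^\pi(\gamma)$. If $\DT_0(\gamma)\ne0$, this size is $O(1+|\gamma|)$ by Lemma \ref{bounded}(1). Hence $\log|\DT_0(\gamma)|\le o(|\gamma|)$.
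\end{proof}

\subsection{Recovering the torsor}
Fix $\tau$. Let $p:\mathbb T_\tau\to E_\tau=\C/(\ZZ+\tau\ZZ)$ be the projection to $\zeta$, and let $U\subset E_\tau$ be the complement of the points of order at most $d_0$.

For vertical $D$, the bundle $\cL_D$ has degree zero on the fibers of $p$, and it is nontrivial on the fibers over $U$. So $Rp_*\cL_D$ vanishes on $U$. For horizontal $D$, the restriction of $\cL_D$ to a fiber is defined by the unimodular form of $\pic(S)$, which has one positive direction. So $Rp_*\cL_D=\mathcal M_D[-1]$ for a line bundle $\mathcal M_D$ on $E_\tau$.

Let $\cQ$ be any $\mathcal G$-torsor. Its vertical quotient has a unique section over $p^{-1}(U)$. This section reduces $\cQ$ to a torsor under the horizontal ideal, which has a class
$$\Psi(\cQ)\in\bigoplus_{D\text{ horizontal}}H^0(U,\mathcal M_D).$$
The construction commutes with pullback by $M\in\SL$.

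\begin{lem}\label{rigid}
Suppose that $\Psi(\cQ)=\Psi(\cQ')$, and that the class of $\cQ$ in $H^1(\mathbb T_\tau,\cL_\sigma)=H^0(E_\tau,\mathcal M_\sigma)$ vanishes nowhere. Then $\cQ\cong\cQ'$.
\end{lem}
\begin{proof}
The torsors are isomorphic over $p^{-1}(U)$. The isomorphism is unique, since $p_*\cL_D=0$ for all $D$. We extend it by adding the pairs of classes $\pi^*C$, $\sigma+\pi^*C$ one at a time. The case $C=0$ is clear.

At each later stage the new classes form an abelian ideal, on which only $\cL_\sigma$ acts nontrivially. The difference of the two torsors is represented by a pair $(\omega,\omega')$ of smooth $(0,1)$-forms with values in $\cL_{\pi^*C}$ and $\cL_{\sigma+\pi^*C}$. Over $U$ it is a coboundary:
$$\omega=\bar\partial\phi,\qquad\omega'=\bar\partial\phi'+\{A_\sigma,\phi\},$$
where $A_\sigma$ represents the class $\sigma$ part of $\cQ$.

Let $t=\zeta-\zeta_0$ be the coordinate at a point $\zeta_0\notin U$. The coherent sheaf $R^1p_*\cL_{\pi^*C}$ is killed there by a power of $t$. So $\phi$ is locally the sum of a smooth and a meromorphic section. Suppose that it has a pole of order $k\ge1$. The leading coefficient $\rho$ is a nonzero holomorphic section of a line bundle of degree zero on the fiber, so it vanishes nowhere. By \eqref{bracket}, $t^{k+1}\{A_\sigma,\phi\}$ tends to a nonzero multiple of $\rho A_\sigma$ as $t\to0$. This form has nonzero class on the fiber. But on nearby fibers $\{A_\sigma,\phi\}$ has the same class as $\omega'$, which stays bounded. This is a contradiction.

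So $\phi$ is smooth on $\mathbb T_\tau$, and we may assume $\omega=0$ and $\phi=0$. Then $\omega'$ defines a section of the line bundle $\mathcal M_{\sigma+\pi^*C}$ which vanishes on $U$. Hence it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Choose $C_0$ with $D\in\Delta$. By Proposition \ref{conv} the torsors $\cP_\tau$ are defined. For a horizontal class consider the following closed $(0,1)$-form on the fibers of $p$:
$$\vartheta=\sum_{x\in\pic(S)+\lambda/2}q^{-x^2/2}\,\ee(xw'-\lambda x/2)\,e^{-\pi u_x^2}\,\bar\partial u_x,\qquad u_x=\sqrt{2\tau_2/\lambda^2}\;\lambda\Big(x-\frac{\operatorname{Im}w'}{\tau_2}\Big).$$
Integrate a Fourier coefficient of a closed form along a line in the direction $\operatorname{Im}w\in\RR\lambda$. This kills exact forms, as in Step 1 of Proposition \ref{harmonic}, and it does not kill $\vartheta$. So $\vartheta$ is a frame of $\mathcal M_{\sigma+\pi^*C}$, and this integral computes classes in the frame.

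The section of the vertical quotient of $\cP_\tau$ over $U$ satisfies \eqref{section} for $L=H$, so it equals $\mathsf k$. A smooth section $\mathsf k\exp\phi$ of $\cP_\tau$ then satisfies $T_H\phi-\phi=\psi$, by \eqref{psi}. The integral of $\bar\partial\phi$ telescopes to $-\operatorname{Av}\psi$. Proposition \ref{mero} therefore gives
$$\Psi(\cP_\tau)_{\sigma+\pi^*C}=(-1)^{\lambda C}\,Z_C(\tau,\zeta)\,\eta^{-e(S)}\,\vartheta.$$

First let $C=0$. The form $\vartheta$ is a constant times $\tau_2^{-1/2}\lambda\,d\bar w$ times a Siegel theta function of the unimodular lattice $\pic(S)$, with both characteristics equal to $\lambda/2$. By Poisson summation this theta function has weight $(\frac{b_2(S)-1}2,\frac12)$ for $\SL$. Since $e(S)=b_2(S)+2$, the form $\eta^{-e(S)}\vartheta$ is invariant under \eqref{slash} up to a character of $\SL$. The character is trivial on $\tau\mapsto\tau+1$, because $N+c_2(X)D/24\in\ZZ$ for every charge. This element generates the abelianization, so the character is trivial.

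For general $C$, formula \eqref{square} shows that \eqref{slash} has the additional factor
$$v(M)^{-12\lambda C}\;\ee\Big(-\frac{c\,C(C-\lambda)\,\zeta^2}{2(c\tau+d)}\Big).$$
By Proposition \ref{jacobi} it is canceled by the automorphy factor of $Z_C$. Hence $\Psi(\cP_{M\tau}|M)=\Psi(\cP_\tau)$. Lemma \ref{rigid} gives $\cP_{M\tau}|M\cong\cP_\tau$, and Proposition \ref{criterion} gives \eqref{Sdual}.
\end{proof}

\begin{thebibliography}{AFKPS}
\bibitem[AFKPS]{AFKPS} S. Alexandrov, S. Feyzbakhsh, A. Klemm, B. Pioline, T. Schimannek, \emph{Pushing the boundaries: new MSW invariants for compact Calabi-Yau threefolds}, arXiv:2612.02600.
\bibitem[AMP]{AMP} S. Alexandrov, J. Manschot, B. Pioline, \emph{S-duality and refined BPS indices}, Comm. Math. Phys. 380 (2020).
\bibitem[AP]{AP} S. Alexandrov, B. Pioline, \emph{Black holes and higher depth mock modular forms}, Comm. Math. Phys. 374 (2020), arXiv:1808.08479.
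\bibitem[BCR]{BCR} S. Beentjes, J. Calabrese, J. Rennemo, \emph{A proof of the Donaldson-Thomas crepant resolution conjecture}, Invent. Math. 229 (2022).
\bibitem[BR]{BR} K. Behrend, P. Ronagh, \emph{The inertia operator on the motivic Hall algebra}, Compos. Math. 155 (2019).
\bibitem[BCD]{BCD} V. Bouchard, T. Creutzig, D.-E. Diaconescu, C. Doran, C. Quigley, A. Sheshmani, \emph{Vertical D4-D2-D0 bound states on K3 fibrations and modularity}, Comm. Math. Phys. 350 (2017).
\bibitem[BM]{BM} T. Bridgeland, A. Maciocia, \emph{Fourier-Mukai transforms for K3 and elliptic fibrations}, J. Algebraic Geom. 11 (2002).
\bibitem[BK]{BK} I. Burban, B. Kreussler, \emph{Derived categories of irreducible projective curves of arithmetic genus one}, Compos. Math. 142 (2006).
\bibitem[CLM]{CLM} K. Chan, N. C. Leung, Z. N. Ma, \emph{Scattering diagrams from asymptotic analysis on Maurer-Cartan equations}, J. Eur. Math. Soc. 24 (2022).
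\bibitem[DMZ]{DMZ} A. Dabholkar, S. Murthy, D. Zagier, \emph{Quantum black holes, wall crossing, and mock modular forms}, arXiv:1208.4074.
\bibitem[D]{D} D.-E. Diaconescu, \emph{Vertical sheaves and Fourier-Mukai transform on elliptic Calabi-Yau threefolds}, Commun. Number Theory Phys. 10 (2016).
\bibitem[GS]{GS} A. Gholampour, A. Sheshmani, \emph{Donaldson-Thomas invariants of 2-dimensional sheaves inside threefolds and modular forms}, Adv. Math. 326 (2018).
\bibitem[GSY]{GSY} A. Gholampour, A. Sheshmani, S.-T. Yau, \emph{Localized Donaldson-Thomas theory of surfaces}, Amer. J. Math. 142 (2020).
\bibitem[HKK]{HKK} M. Huang, S. Katz, A. Klemm, \emph{Topological string on elliptic CY 3-folds and the ring of Jacobi forms}, arXiv:1501.04891.
\bibitem[HL]{HL} D. Huybrechts, M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge, 2010.
\bibitem[J1]{J} D. Joyce, \emph{Configurations in abelian categories III}, Adv. Math. 215 (2007).
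\bibitem[J2]{J2} D. Joyce, \emph{Holomorphic generating functions for invariants counting coherent sheaves on Calabi-Yau 3-folds}, Geom. Topol. 11 (2007).
\bibitem[JS]{JS} D. Joyce, Y. Song, \emph{A theory of generalized Donaldson-Thomas invariants}, Mem. Amer. Math. Soc. 217 (2012).
\bibitem[KMW]{KMW} A. Klemm, J. Manschot, T. Wotschke, \emph{Quantum geometry of elliptic Calabi-Yau manifolds}, Commun. Number Theory Phys. 6 (2012).
\bibitem[KMPS]{KMPS} A. Klemm, D. Maulik, R. Pandharipande, E. Scheidegger, \emph{Noether-Lefschetz theory and the Yau-Zaslow conjecture}, J. Amer. Math. Soc. 23 (2010).
\bibitem[LR]{LR} A.-M. Li, Y. Ruan, \emph{Symplectic surgery and Gromov-Witten invariants of Calabi-Yau 3-folds}, Invent. Math. 145 (2001).
\bibitem[L]{L} J. Li, \emph{A degeneration formula of GW-invariants}, J. Differential Geom. 60 (2002).
\bibitem[MSW]{MSW} J. Maldacena, A. Strominger, E. Witten, \emph{Black hole entropy in M-theory}, JHEP 12 (1997).
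\bibitem[M]{M} J. Manschot, \emph{Stability and duality in $\mathcal N=2$ supergravity}, Comm. Math. Phys. 299 (2010).
\bibitem[MP1]{MP} D. Maulik, R. Pandharipande, \emph{Gromov-Witten theory and Noether-Lefschetz theory}, Clay Math. Proc. 18 (2013).
\bibitem[MP2]{MP2} D. Maulik, R. Pandharipande, \emph{A topological view of Gromov-Witten theory}, Topology 45 (2006).
\bibitem[OP]{OP} G. Oberdieck, A. Pixton, \emph{Gromov-Witten theory of elliptic fibrations: Jacobi forms and holomorphic anomaly equations}, Geom. Topol. 23 (2019), arXiv:1709.01481.
\bibitem[OS]{OS} G. Oberdieck, J. Shen, \emph{Curve counting on elliptic Calabi-Yau threefolds via derived categories}, J. Eur. Math. Soc. 22 (2020), arXiv:1608.07073.
\bibitem[PT]{PT} R. Pandharipande, R. P. Thomas, \emph{The Katz-Klemm-Vafa conjecture for K3 surfaces}, Forum Math. Pi 4 (2016).
\bibitem[Pa]{P} J. Pardon, \emph{Universally counting curves in Calabi-Yau threefolds}, arXiv:2308.02948.
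\bibitem[PR]{PR} B. Pioline, R. Raj, \emph{Black hole quantum mechanics and generalized error functions}, arXiv:2507.08551.
\bibitem[PS]{PS} B. Pioline, T. Schimannek, \emph{Revisiting the quantum geometry of torus-fibered Calabi-Yau threefolds}, preprint.
\bibitem[Po]{Po} A. Polishchuk, \emph{Indefinite theta series of signature $(1,1)$ from the point of view of homological mirror symmetry}, Adv. Math. 196 (2005).
\bibitem[Sh]{Sh} A. Sheshmani, \emph{Surface sheaves on Calabi-Yau threefolds II, III}, arXiv:2611.26217, arXiv:2612.11202.
\bibitem[T]{T} Y. Toda, \emph{Hall algebras in the derived category and higher rank DT invariants}, Algebr. Geom. 7 (2020).
\bibitem[Z]{Z} S. Zwegers, \emph{Mock theta functions}, thesis, Utrecht, 2002.
\end{thebibliography}

\end{document}
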